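# A combination theorem and Cannon–Thurston maps for complexes of hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a group $G$ act cocompactly on a simplicial complex satisfying a linear isoperimetric inequality, with hyperbolic vertex stabilizers in which the edge stabilizers are quasiconvex. We prove that $G$ is hyperbolic if and only if the action satisfies an annuli flaring condition. This extends the Bestvina–Feighn theorem from graphs of groups to complexes of groups, as asked by M. Kapovich. We also prove that when $G$ is hyperbolic, every vertex stabilizer admits a Cannon–Thurston map. No acylindricity, finite-index, local finiteness or CAT(0) hypothesis is needed.

## 1. Introduction

### Previous results

Bestvina and Feighn [BF] proved that a finite graph of hyperbolic groups with quasiconvex edge groups has hyperbolic fundamental group if annuli flare. Gersten [Ge] proved the converse. M. Kapovich [K, Problem 90] asked for an extension to complexes of groups; see also [ST, Problem 1] and [Ha]. With infinite edge groups, the known results are of three kinds.

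* **Finite-index inclusions.** Mj and Sardar [MS], following Hamenstädt, treat non-elementary local groups when all local maps have finite-index image. A variant for graph bundles with improperly embedded fibres appears in [DDLRS].
* **Acylindrical actions.** Martin [M] treats CAT(0) complexes. Martin and Osajda [MO] treat certain combinatorially non-positively curved complexes.
* **Trees of bundles.** Halder [Ha] treats complexes of the first kind joined to one another by single edges.

A *Cannon–Thurston map* for hyperbolic groups $H\le G$ is a continuous extension $H\cup\partial H\to G\cup\partial G$ of the inclusion. It need not exist [BR]. For local groups and suitable subcomplexes of groups, existence is known for graphs of groups [Mi, KS], for finite-index inclusions [MS, KrS], and when the local groups are quasiconvex in $G$ [ST]. Sardar and Tomar [ST, Problem 2] record that the general question is open even for a vertex group.

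### New results

Throughout, $G$ acts simplicially on a connected simplicial complex $B$ with finitely many orbits of simplices. The main example is the development of a finite developable complex of groups. We assume:

**(H1)** Each vertex stabilizer $G_v$ is hyperbolic. For each edge $uv$, the group $G_u\cap G_v$ is quasiconvex in $G_u$ and in $G_v$.

**(H2)** There is $\kappa$ such that each edge loop of length $\ell$ in $B$ bounds a disc diagram with at most $\kappa\ell$ triangles.

Let $d_B$ be the metric on the 1-skeleton. An edge path $(v_i)$ is a *$K$-quasigeodesic* if $|i-j|\le K\,d_B(v_i,v_j)$ for all $i,j$. Choose Cayley graphs $(X_v,d_v)$ of the groups $G_v$ equivariantly. For $g\in G_v$ put $\tau_v(g)=\lim_j d_v(x,g^jx)/j$.

**Definition.** The action *flares* if for each $K$ there are $\lambda>1$ and $m\geq 1$ such that
$$\lambda\,\tau_{v_0}(g)\le\max\{\tau_{v_{-m}}(g),\tau_{v_m}(g)\}$$
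whenever $g$ fixes a $K$-quasigeodesic $v_{-m},\dots,v_m$ pointwise.

**Theorem A.** *Assume (H1) and (H2). Then $G$ is hyperbolic if and only if the action flares.*

**Theorem B.** *Assume (H1) and (H2), and that $G$ is hyperbolic. Let $B_0$ be a connected, quasi-isometrically embedded subgraph of $B^{(1)}$. Let $H\le G$ preserve $B_0$, act cocompactly on it, and contain $G_v$ for every vertex $v\in B_0$. Then $H$ is hyperbolic and $H\le G$ admits a Cannon–Thurston map. Moreover, there is $C$ such that the Gromov products at the identity satisfy*
$$(x|y)^G\ \ge\ C^{-1}\log\bigl(1+(x|y)^H\bigr)-C\qquad(x,y\in H).$$
*In particular, every vertex stabilizer admits a Cannon–Thurston map.*

Condition (H2) holds exactly when $B^{(1)}$ is Gromov hyperbolic and loops of bounded length have bounded area [BH, III.H.2]. The second requirement is automatic for trees, for simply connected locally finite $B$, and for Halder's complexes. It is also automatic for CAT(0) complexes with finitely many shapes: cone off the loop and use simplicial approximation. So the theorems apply to every non-positively curved finite complex of groups that satisfies (H1) and has hyperbolic development.

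One cannot replace (H2) in Theorem A by "$B$ is contractible and $B^{(1)}$ is hyperbolic". The group $\mathbb Z^2$ acts on the join of two simplicial lines with cyclic or trivial stabilizers. This action flares vacuously, because the join is bounded.

Problem 2 of [ST] also allows distorted subcomplexes. We do not treat those.

### Method

The main tool is the *ladder* of Mitra [Mi] and Mj–Pal [MP]: one flows a fibre geodesic through neighbouring fibres and retracts onto the result. Over a general complex, the flow depends on the route taken and its errors accumulate.

We shrink the fibres, keep the base at its original scale, and pass to an ultralimit. There the errors vanish. The flow lines assemble into convex leaves, and ladders become intervals in a tree of leaves. Cutting loops into ladders gives a subquadratic area estimate, and the Cartan–Hadamard theorem returns us to $G$.

Stacks of real trees were used for mapping tori by Gautero [Ga]. Kapovich and Kleiner [KK] combine ultralimits with the Cartan–Hadamard theorem. The integrals in §5 follow an idea of Wenger [W].

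We use standard facts about hyperbolic spaces [BH], including the Morse lemma, and the following three results.

**(T1)** (Gromov; [Co, Theorem A.1].) Let $\sigma>10^7\delta$. Suppose that all $\sigma$-balls of a length space satisfy the four-point condition with constant $\delta$, and that its fundamental group is normally generated by loops of diameter less than $10^{-5}\sigma$. Then the space is $300\delta$-hyperbolic.

**(T2)** [CDP, Ch. 3, Theorem 1.4] In a $\delta$-hyperbolic space, a path that is a $(K,K)$-quasigeodesic at a sufficiently large scale is a global quasigeodesic. The scale and the resulting constants depend only on $\delta$ and $K$. If triangles are $\delta$-slim, a $12\delta$-local geodesic is a $(2,2\delta)$-quasigeodesic [BH, III.H.1.13].

**(T3)** [Br] A group acting cocompactly on a simply connected complex, with finitely presented vertex stabilizers and finitely generated edge stabilizers, is finitely presented.

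## 2. The total space

For one edge $uv$ in each orbit, join a vertex of $X_u$ to a vertex of $X_v$ by an edge, and add all translates of this edge. We obtain a connected, locally finite graph $X$ with a proper cocompact $G$-action and an equivariant surjection $p:X\to B^{(1)}$.

Edges in the fibres $X_v$ are *vertical*, and the others are *horizontal*. Fix an integer $\delta\ge1$ such that $B^{(1)}$ and all fibres have $\delta$-slim triangles. We record four facts.

**(X1)** For each $E$ there are finitely many orbits of pairs of vertices at distance at most $E$. In particular, distance in a fibre is bounded by a function of distance in $X$.

**(X2)** Two horizontal edges over $uv$, together with geodesics in $X_u$ and $X_v$ joining their ends, form a *rectangle*. Each vertex of one vertical side is joined to the other side by a path of uniformly bounded length lying over $uv$. Indeed, by (H1), a geodesic in $G_u\cap G_v$ gives a sequence of horizontal edges whose ends trace uniform quasigeodesics in both fibres.

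**(X3)** By (H1), there is $\Lambda\geq1$ with $\tau_u(g)\le\Lambda\tau_v(g)$ whenever $g$ fixes the edge $uv$ pointwise.

**(X4)** By (T3), $\pi_1X$ is normally generated by loops of length at most some $\ell_0\ge3$.

A *polygonal path with $N$ pieces* is a concatenation of $N$ paths, each a horizontal edge or a geodesic of a fibre. In the next two lemmas the lengths of the pieces are unrestricted.

**Lemma 2.1.** *For each $N$ there is $E$ with the following property. Let $\gamma$ be a vertical geodesic, and let $\alpha$ be a polygonal path with at most $N$ pieces and the same endpoints. Then there is a set $\mathcal E$ of at most $(3\kappa+1)N$ edges of $B$ such that each vertex of $\gamma$ is joined to $\alpha$ by a path of length at most $E$ whose horizontal edges lie over $\mathcal E$.*

*Proof.* Modulo 2, the loop $p\alpha$ is the sum of the boundaries of at most $\kappa N$ triangles. Lift each boundary to a polygonal loop with three horizontal edges and uniformly bounded length. List the horizontal edges of $\alpha$ and of these loops, with multiplicity, and let $\mathcal E$ be the set of their images.

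An even number of listed edges lie over each edge of $B$. Pair them off and complete each pair to a rectangle. Let $\mathcal S$ be the list consisting of $\gamma$ and the vertical pieces of $\alpha$, of the lifted triangles, and of the rectangles. Each vertex of $X$ occurs an even number of times as an endpoint of a member of $\mathcal S$.

In each fibre involved, choose a vertex $o$ and a geodesic $[o,a]$ to each such endpoint $a$. Each member $[a,b]$ of $\mathcal S$ now lies in a triangle $oab$. Choose a centre of that triangle, meaning a point within $\delta$ of all three sides. Call these centres, and the vertices of the lifted triangles, *special*. Their number is bounded in terms of $N$.

Suppose no $E$ works. Then for each $j$ there is such a configuration in which some vertex of $\gamma$ is not joined to $\alpha$ by a path of length at most $2j$ over $\mathcal E$. This vertex is more than $2j$ from the ends of $\gamma$, measured along $\gamma$. Since $X$ has bounded valence, we can move it at most $j$ along $\gamma$ to a vertex $z$ whose distance from the special points tends to infinity with $j$.

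Pass to a subsequence so that the combinatorial pattern is constant, and so that each chosen geodesic either stays at bounded $X$-distance from $z$ or moves off to infinity. Call geodesics of the first kind *near*.

Each triangle $oab$ has an even number of near sides. One near side forces a second by slimness, while three would, by (X1), put the centre at bounded distance from $z$. Summing over triangles, each fibre contains an even number of near members of $\mathcal S$. No side of a lifted triangle is near. By (X2), the vertical sides of a rectangle are either both near or both not near.

Consider the fibres that can be reached from the fibre of $\gamma$ by crossing near rectangles. Together they contain an even number of near members of $\mathcal S$. The rectangles contribute an even number, and $\gamma$ is near. So one of these fibres contains a near piece of $\alpha$. By (X1) and (X2), $z$ is joined to that piece by a path of bounded length over $\mathcal E$. For large $j$ this is a contradiction. ∎

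Call a path from $x$ to $y$ in $X$ *straight* if it is shortest among the paths from $x$ to $y$ with exactly $d_B(px,py)$ horizontal edges. Such paths exist. They are embedded and polygonal, they project to geodesics, and their subpaths are straight. Vertical geodesics are straight. By (X1), the length of a straight path is at most $F(d_X(x,y))$ for some increasing function $F$.

**Lemma 2.2.** *For each $N$ there is $E$ with the following property. If $\mu$ is straight and $\alpha$ is a polygonal path with at most $N$ pieces and the same endpoints, then $\mu$ lies in the $E$-neighbourhood of $\alpha$, and $\operatorname{length}\mu\le E(\operatorname{length}\alpha+1)$.*

*Proof.* The path $\mu$ has at most $2N+1$ pieces. By Lemma 2.1, each vertex of a vertical piece is within some $E_1(N)$ of $\alpha$ or of another piece of $\mu$. In the second case it is within $F(E_1)$ of an end of its own piece. So all but boundedly many vertices of $\mu$ are within $E_1$ of $\alpha$, which gives the first claim. The second follows, after increasing $E$, because $\mu$ is embedded and $X$ has bounded valence. ∎

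**Lemma 2.3.** *There is $K_0$ such that, if $g$ has infinite order and fixes vertices $u,w$ of $B$, then a positive power of $g$ fixes pointwise a $K_0$-quasigeodesic from $u$ to $w$.*

*Proof.* We may assume $d=d_B(u,w)\ge1$. Let $\beta$ be a straight path from $x\in X_u$ to $y\in X_w$. Apply Lemma 2.1 to
$$\gamma=[x,g^qx],\qquad \alpha=\beta\cdot[y,g^qy]\cdot(g^q\beta)^{-1},\qquad N=7d .$$
The $\langle g\rangle$-orbit of $x$ is a quasigeodesic in $X_u$. So each $g^ix$ with $0\le i\le q$ is joined to $\alpha$ by a path $\pi_i$ over $\mathcal E$, of length bounded independently of $i$ and $q$. By properness of the action, all but boundedly many $\pi_i$ end in $X_w$.

The number of possible pairs $(g^{-i}\pi_i,\,p\pi_i)$ is bounded independently of $q$. For large $q$, two paths $\pi_i,\pi_j$ ending in $X_w$, with $i<j$, therefore give the same pair. Then $g^{j-i}$ fixes $p\pi_i$ pointwise. This path contains a path from $u$ to $w$ of length at most $|\mathcal E|\le K_0d$, where $K_0=7(3\kappa+1)$.

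Now take a shortest path from $u$ to $w$ that is fixed by a positive power of $g$. Its subpaths have the same minimality property, so it is a $K_0$-quasigeodesic. ∎

## 3. The flaring condition

**Proposition 3.1.** *If $G$ is hyperbolic, the action flares.*

*Proof.* We adapt the usual subdivision argument; compare [MS, Proposition 5.8]. Let $g$ fix a $K$-quasigeodesic $v_{-m},\dots,v_m$, and write $\tau_i=\tau_{v_i}(g)$. We may assume that $g$ has infinite order. Let $A_i:\mathbb R\to X_{v_i}$ be a geodesic from the repelling to the attracting fixed point of $g$.

Let $e$ be a horizontal edge over $v_iv_{i+1}$. Applying (X2) to $g^{-j}e$ and $g^je$ for large $j$ shows that $A_i$ and $A_{i+1}$ are uniformly Hausdorff close in $X$. By (X1), the resulting correspondence is a uniform quasi-isometry of $\mathbb R$. It is therefore uniformly close to an increasing homeomorphism $\theta_i$. The ends of the edges $g^je$ track both lines, so $\theta_i(t)/t\to\tau_{i+1}/\tau_i$ as $t\to\infty$.

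Starting at $A_0(t)$ and applying the maps $\theta_i^{\pm1}$ gives points $\sigma_t(i)\in A_i$ for $|i|\le m$. Consecutive points are uniformly close, and the sequence projects to $(v_i)$. So $\sigma_t$ is a quasigeodesic in $X$, with constants independent of $g$, $m$ and $t$. The constants $D_0,D_1,T$ below are likewise independent of $g$, $m$ and $t$.

By hyperbolicity, $\sigma_t(0)$ is within some $D_0$ either of $\sigma_{t'}$ or of one of the two geodesics $[\sigma_t(\pm m),\sigma_{t'}(\pm m)]$. In the first case, projecting to $B$ shows that $d_X(\sigma_t(0),\sigma_{t'}(0))\le D_1$ for some $D_1$. By (X1), we can choose $T$ so that this is impossible for $t'=t+T$. Then one of the two end geodesics has length at least $m/K-D_0$.

Sum over $t=0,T,\dots,(j-1)T$, divide by $j$, and let $j\to\infty$. Since the $\theta_i$ are increasing, the parameter differences along $A_{\pm m}$ telescope, and we get
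$$T(\tau_{-m}+\tau_m)/\tau_0\ \ge\ m/K-D_0 .$$
For large $m$ this gives flaring with $\lambda=2$. ∎

**From now on we assume that the action flares.**

**Lemma 3.2.** *For all $k$ and $\varepsilon>0$ there is $M$ with the following property. Suppose that $g$ fixes $u,v,w$, that $v$ is within $k$ of a geodesic $[u,w]$, and that $d_B(v,\{u,w\})\ge M$. Then $\tau_v(g)\le\varepsilon(\tau_u(g)+\tau_w(g))$.*

*Proof.* We may assume that $g$ has infinite order, and we may replace $g$ by a power. By Lemma 2.3, $g$ then fixes a $K_0$-quasigeodesic $(v_i)$ from $u$ to $w$. Some $v_j$ is at bounded distance from $v$. Lemma 2.3 and (X3) give $\tau_v(g)\le C(k)\tau_j$, where $\tau_i=\tau_{v_i}(g)$.

Take $\lambda,m$ as in the definition of flaring, for $K_0$. After reversing the path if necessary, $\tau_{j+m}\ge\lambda\tau_j$. Flaring at $v_{j+m}$ then forces $\tau_{j+2m}\ge\lambda\tau_{j+m}$, and so on. Hence
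$$\tau_w(g)\ge\Lambda^{-m}\lambda^{\lfloor d_B(v_j,w)/m\rfloor}\tau_j,$$
which proves the lemma for large $M$. ∎

## 4. Ladders in the limit

Let $d_n$ be the path metric on $X$ in which vertical edges have length $1/n$ and horizontal edges have length 1. Fix a non-principal ultrafilter $\omega$. Limits in $n$, and the phrase "almost all $n$", refer to $\omega$. For a sequence of base vertices $o_n$, put
$$Z=\lim\,(X,d_n,o_n),\qquad B_\omega=\lim\,(B^{(1)},d_B,po_n).$$
The graph $B_\omega$ has $\delta$-slim triangles. **No constant below depends on the base vertices.**

By a *point* of $Z$ we mean one represented by vertices of $X$, so we exclude interior points of horizontal edges. The map $p$ sends points to vertices of $B_\omega$ and is 1-Lipschitz.

By a *path* in $Z$ we mean a limit of polygonal paths with boundedly many pieces and bounded $d_n$-length. It consists of finitely many horizontal edges and vertical segments. Write $|\alpha|$ for the limit of the $d_n$-lengths, and $\|\alpha\|$ for the contribution of the vertical pieces. Distances in $Z$ are realized by paths. Two representatives of a point differ by a vertical geodesic with $o(n)$ edges, so paths can be concatenated. A path is *straight* if it is a limit of straight paths.

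Two points lie on the same *leaf* if they are joined by a path with $\|\alpha\|=0$. Sequences at bounded distance in the unscaled graph $X$ represent points of the same leaf.

**Lemma 4.1.** *There is an increasing function $h$ such that the following hold.*

1. *Any points $x,y$, with any representatives, are joined by a straight path.*
2. *Let $\mu$ be straight, and let $\alpha$ be a path with the same endpoints and at most $N$ horizontal edges. Then $\alpha$ meets every leaf that $\mu$ meets, and $\|\mu\|\le h(N)\|\alpha\|$.*
3. *A straight path between two points of a leaf stays in that leaf. The map $p$ embeds each leaf isometrically in $B_\omega$.*

*Proof.* Apply Lemma 2.2 to representatives of a path from $x$ to $y$. It bounds the $d_n$-lengths of the straight paths between the representatives, which gives (1). It also gives the first claim of (2).

For the inequality, replace the maximal vertical subpaths of $\alpha$ by geodesics, leaving at most $2N+1$ pieces. Then apply Lemma 2.2 and divide by $n$. Statement (3) is the case $\|\alpha\|=0$, since straight paths project to geodesics. ∎

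For leaves $\xi,\eta$, let $I(\xi,\eta)$ be the set of leaves met by every path from $\xi$ to $\eta$. The union of these leaves is the **ladder** from $\xi$ to $\eta$. In this notation we let points stand for their leaves. By definition,
$$I(\xi,\eta)\subset I(\xi,\zeta)\cup I(\zeta,\eta).\tag{1}$$

By Lemma 4.1, a straight path from $\xi$ to $\eta$ meets exactly the leaves of $I(\xi,\eta)$. It meets each in a connected subpath of vertical length zero, so it orders $I(\xi,\eta)$ linearly. Subpaths of straight paths are straight. Hence, for $\zeta\in I(\xi,\eta)$, the sets $I(\xi,\zeta)$ and $I(\zeta,\eta)$ are the initial and final segments determined by $\zeta$. In particular, the order does not depend on the straight path.

The next lemma is an exact form of the ladder retraction of [Mi, MP].

**Lemma 4.2.** *For leaves $\xi,\eta$ and a point $z$, the set $I(\xi,\eta)\cap I(\xi,z)\cap I(\eta,z)$ consists of a single leaf $\Pi(z)$, called the median. If $\Pi(z)\ne\Pi(z')$, then every path from $z$ to $z'$ meets both $\Pi(z)$ and $\Pi(z')$.*

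*Proof.* Take a triangle of straight paths with vertices in $\xi$, in $\eta$, and at $z$. In the approximating triangles, each side lies in a bounded $X$-neighbourhood of the other two, by Lemma 2.2. By connectedness, some vertex is at bounded $X$-distance from all three sides. The leaf of its limit is a median.

Suppose that $\zeta<\zeta'$ in $I(\xi,\eta)$ are both medians. Since $\zeta\in I(\xi,\zeta')$, the leaf $\zeta$ precedes $\zeta'$ in $I(\xi,z)$, so $\zeta\notin I(\zeta',z)$. Since $\zeta'\in I(\eta,\zeta)$, the leaf $\zeta'$ precedes $\zeta$ in $I(\eta,z)$, so $\zeta\in I(\zeta',z)$. This contradiction proves uniqueness.

Finally, suppose $\zeta=\Pi(z)<\zeta'=\Pi(z')$. Then $\zeta'\in I(\zeta,\eta)\subset I(z,\eta)$, so uniqueness gives $\zeta'\notin I(\xi,z)$. But $\zeta'\in I(\xi,z')$, so (1) gives $\zeta'\in I(z,z')$. The argument for $\zeta$ is symmetric. ∎

To use flaring in $Z$, we approximate vertical segments by axes of group elements.

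**Lemma 4.3.** *Let $\mu,\alpha,\beta$ be paths from a leaf $\xi$ to a leaf $\eta$, with $\mu$ straight. The vertical part of $\mu$ can be cut into finitely many nondegenerate segments $t$, each a limit of geodesics $[y_n,g_ny_n]\subset X_{v_n}$, such that:*

1. *the $\langle g_n\rangle$-translates of $[y_n,g_ny_n]$ form a $12\delta$-local geodesic, so that $|t|\le2\lim\tau_{v_n}(g_n)/n$;*
2. *there are vertical subsegments $s$ of $\alpha$ and $s'$ of $\beta$, lying over $(u_n)$ and $(w_n)$ respectively and meeting the same leaves as $t$, such that $g_n$ fixes $u_n,v_n,w_n$ and*
$$\lim\tau_{u_n}(g_n)/n\le|s|,\qquad\lim\tau_{w_n}(g_n)/n\le|s'| .$$

*Proof.* Extend $\alpha$ and $\beta$ by paths in $\xi$ and $\eta$ so that they have the same endpoints as $\mu$. Work with the $n$-th representatives and unscaled distances. In this proof, "bounded" means bounded independently of $n$. We allow degenerate vertical pieces, so that every vertex of a polygonal path lies on a vertical piece.

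By Lemma 2.2, each vertex of $\mu_n$ is boundedly close to a vertical piece of $\alpha_n$. If two vertices of a vertical piece of $\mu_n$ are boundedly close to the same piece of $\alpha_n$, then so is the whole segment between them, again by Lemma 2.2. The same holds for $\beta_n$. So, apart from boundedly many edges, the vertical part of $\mu_n$ consists of boundedly many segments, each lying within a bounded distance $E$ of one vertical piece of $\alpha_n$ and one of $\beta_n$.

Consider such a segment in $X_v$, with the two pieces lying in $X_u$ and $X_w$. Colour each of its vertices $y$, except the last $12\delta$, by the $G$-orbit of the triple
$$(\text{the subsegment of length }12\delta\text{ starting at }y,\ u,\ w).$$
Since $y$ is within $E$ of $X_u$ and $X_w$, there are boundedly many colours.

Go from the first vertex to the last vertex of the same colour, advance one edge, and repeat. Apart from boundedly many edges, this cuts the segment into boundedly many segments $[y,gy]$, where $g$ carries the triple of $y$ to that of $gy$. Discard those of length $o(n)$. For the others, $g$ fixes $u,v,w$, and the matching subsegments of length $12\delta$ give (1), by (T2).

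Choose $y_1,y_2$ on the piece in $X_u$, within $E$ of $y$ and $gy$ respectively. By (X1),
$$\tau_u(g)\le d_u(y_1,gy_1)\le d_u(y_1,y_2)+O(1).$$
The limit $s$ of $[y_1,y_2]$ joins the same two distinct leaves as $t$. So it meets the same leaves as $t$, and it belongs to the original path $\alpha$. The segment $s'$ is obtained in the same way. ∎

**Lemma 4.4 (ladders are narrow in the middle).** *For each $\varepsilon>0$ there is $m$ with the following property. Let $a,b\in\xi$ and $a',b'\in\eta$. Let $\alpha$ join $a$ to $a'$, let $\beta$ join $b$ to $b'$, and put $L=|\alpha|+|\beta|$. Let $\sigma$ and $\sigma'$ be straight paths from $a$ to $b$ and from $a'$ to $b'$. Then each point $z\in\sigma$ at distance at least $L+m$ from $a$ and $b$ is joined to $\sigma'$ by a straight path with at most $2\delta$ horizontal edges and vertical length at most $\varepsilon L$.*

*Proof.* Take $m>2\delta$. Quadrilaterals in $B_\omega$ are $2\delta$-slim, so there is $z'\in\sigma'$ with $d_B(pz,pz')\le2\delta$. Apply Lemma 4.3 to a straight path $\mu$ from $z$ to $z'$.

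For each resulting segment $t$, the vertices $u$ and $w$ are within $L$ of $pa$ and $pb$ respectively, and $v$ is within $2\delta$ of $pz$. By slimness again, $v$ is within $4\delta$ of $[u,w]$. It is at distance at least $m-2\delta$ from $u$ and $w$. For large $m$, Lemma 3.2 with $k=4\delta$ and $\varepsilon/2$ gives
$$|t|\le\varepsilon(|s|+|s'|).$$
Different segments $t$ share at most one leaf. So the corresponding segments $s$ have disjoint interiors in $\alpha$, and likewise for the segments $s'$ in $\beta$. Summing gives $\|\mu\|\le\varepsilon L$. ∎

## 5. A subquadratic estimate

For $A\subset Z$, let $A'$ be the union of $A$ and all straight paths between its points.

**Proposition 5.1.** *There is a nondecreasing function $\psi_0(\ell)=o(\ell^2)$ with the following property. Let $\gamma$ be a loop in $Z$ of length at most $\ell$, and let $f_1,f_2:\gamma''\to\mathbb R$ be 1-Lipschitz along paths in $\gamma''$. Then $\left|\int_\gamma f_1\,df_2\right|\le\psi_0(\ell)$.*

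*Proof.* Write $J(\alpha)=\int_\alpha f_1\,df_2$. This is additive under concatenation and changes sign under reversal. A loop of length $t$ satisfies $|J|\le t^2$. All paths used below lie in $\gamma''$.

Assume $\ell\ge1$. Fix an integer $k\geq1$ and $0<\varepsilon\le1$, and take $m$ from Lemma 4.4. The letter $C$ denotes constants depending only on $\delta$.

*Step 1: triangles in a leaf.* Consider a straight triangle whose vertices lie on $\gamma$ and on one leaf. By Lemma 4.1(3), its sides have length at most $\ell$ and it is $\delta$-slim. Short straight paths cut it into at most $C\ell$ loops of length at most $C$. Hence $|J|\le C\ell$ for this triangle.

*Step 2: ladders.* Let $\alpha,\beta$ be arcs of $\gamma$, each oriented from $\xi$ to $\eta$. In the notation of Lemma 4.4, we claim that
$$|J(\alpha\,\sigma'\beta^{-1}\sigma^{-1})|\le C(L+m)^2+C\ell(\varepsilon L+1).\tag{2}$$
If $|\sigma|\le2(L+m)+2$, the whole loop has length at most $C(L+m)$, and (2) follows.

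Otherwise put $q=\lceil\varepsilon L+1\rceil$. Mark the two points of $\sigma$ at distance $\lceil L+m\rceil$ from its ends. Divide the part between them into at most $\ell/q+1$ arcs of length at most $q$. Join each division point to $\sigma'$ using Lemma 4.4.

Lengths along $\sigma'$ equal distances in $B_\omega$. So we have cut the loop into two loops of length at most $C(L+m)$ and at most $\ell/q+1$ loops of length at most $Cq$. This proves (2).

*Step 3: pairing the arcs of $\gamma$.* Cut $\gamma$ at points $x_1,\dots,x_k,x_{k+1}=x_1$ into arcs of length at most $\ell/k+1$. Let $S$ consist of the leaves of the $x_i$ and the medians of the triples $(x_1,x_i,x_{i+1})$. Then $|S|\le2k$.

Subdivide the $i$-th arc at points on the successive leaves of $I(x_i,x_{i+1})\cap S$. This is possible because, once the arc has reached a leaf $\zeta$, its remainder meets every leaf of $I(\zeta,x_{i+1})$. We obtain at most $2k^2$ arcs in total.

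For $\xi,\eta\in S$, let $\langle\xi,\eta\rangle$ be the oriented 1-chain, in the complete graph on $S$, that runs through $I(\xi,\eta)\cap S$ in order. Splitting each chain at the median gives
$$\langle x_i,x_{i+1}\rangle=\langle x_1,x_{i+1}\rangle-\langle x_1,x_i\rangle .$$
The sum over $i$ is zero. So the arcs joining distinct leaves can be paired in such a way that paired arcs join the same two leaves in opposite directions.

*Step 4: summation.* On each leaf containing subdivision points, choose one of them as a base point, and join it to the others by straight paths. Extend each arc at both ends along these paths. Then $J(\gamma)$ is the sum of $J$ over the extended arcs.

A pair of arcs contributes a loop as in (2) and two triangles as in Step 1. An arc of length $L$ with both ends on one leaf contributes a loop of length at most $2L$ and one such triangle. The numbers $L$ have sum at most $\ell$, and each is at most $2\ell/k+2$. Therefore
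$$|J(\gamma)|\le C\bigl((1/k+\varepsilon)\ell^2+k^2(m^2+\ell)\bigr).$$
Define $\psi_0(\ell)$ to be the infimum of the right side over $k$ and $\varepsilon$. ∎

## 6. Proof of Theorem A

We prove hyperbolicity for a family of spaces that will also give Theorem B. Let $B_0$ be as in Theorem B. For Theorem A take $B_0=B^{(1)}$, so that all the spaces $Y_r$ below coincide.

Put $\phi=d_B(\cdot,B_0)$, and let $Q_r$ be the set of vertices with $\phi\le r$. Since $B_0$ is quasiconvex and quadrilaterals are slim, there is an integer $c\ge1$ such that
$$\phi(x)\le c+\max\{0,\ \phi(a)-d_B(a,x),\ \phi(b)-d_B(b,x)\}\qquad\text{for }x\in[a,b].$$
For integers $r\ge c$ this has three consequences.

**(Q1)** Any $a,b\in Q_r$ are joined in $Q_r$ by an edge path of length at most $d_B(a,b)+4c$. To see this, move each point $c$ steps towards $B_0$, stopping if it reaches $B_0$, and join the results by a geodesic.

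**(Q2)** A geodesic with endpoints in $Q_r$ lies in $Q_{r+c}$.

**(Q3)** A geodesic from $Q_{r+j}$ to $Q_r$ meets $Q_r$ within its first $j+2c$ steps.

Fix an integer $\rho>10c+2+2h(10c+2)$. Let $Y=Y(n)$ be the graph with the same vertices as $X$, in which two vertices span an edge of length 1 if a straight path between them has $d_n$-length at most $\rho$. This graph contains $X$ and is locally finite, and $G$ acts on it properly and cocompactly.

Subpaths of straight paths are straight, so each edge of $Y$ can be homotoped across triangles to a path in $X$. By (X4),
$$\pi_1Y\text{ is normally generated by loops of length at most }\ell_0,\text{ for every }n.\tag{3}$$

For $r\ge c$, let $Y_r$ be the full subgraph of $Y$ on the vertices over $Q_r$. It is connected by (Q1). Given a sequence $r_n\ge c$, let $Z_Q\subset Z$ be the set of points represented by vertices over $Q_{r_n}$. Put $U=Z_Q'''$.

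**Lemma 6.1.** *Every leaf meeting $U$ meets $Z_Q$. If $x,y\in Z_Q$ are joined in $U$ by a path of length $t$, then any representatives satisfy $d_{Y_{r_n}}(x_n,y_n)\le t+1$ for almost all $n$.*

*Proof.* By (Q1), representatives of $x,y\in Z_Q$ are joined over $Q_{r_n}$ by polygonal paths with boundedly many pieces. Lemma 2.2 requires no bound on their lengths, and it shows that every leaf of $I(x,y)$ meets $Z_Q$. Since $I(x,y)$ depends only on the leaves of $x$ and $y$, the first claim follows by iteration.

By (Q2), points of $U$ lie over $Q_{r_n+3c}$. Applying (Q3) to a straight path in a leaf, we see that each point of $U$ is within $5c$ of $Z_Q$ along its leaf.

Cut the given path into at most $t+1$ arcs of length at most 2, and move the cut points into $Z_Q$ in this way. Consecutive points are now joined by paths with at most $10c+2$ horizontal edges and vertical length at most 2. By Lemma 4.1(2) and the choice of $\rho$, their representatives are equal or adjacent in $Y_{r_n}$. ∎

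**Lemma 6.2.** *There is a nondecreasing $\psi(\ell)=o(\ell^2)$ such that, for each $R$, the following holds for almost all $n$. For every $r\ge c$, every edge loop $x_0,\dots,x_\ell=x_0$ in $Y_r$ with $\ell\le R$, and all 1-Lipschitz $f_1,f_2:Y_r\to\mathbb R$,*
$$\Bigl|\sum_i f_1(x_i)\bigl(f_2(x_{i+1})-f_2(x_i)\bigr)\Bigr|\le\psi(\ell).$$

*Proof.* Put $\psi(\ell)=\psi_0(\rho\ell)+(\rho^2+3)\ell+1$. Suppose the lemma fails for some $R$, and choose counterexamples for almost all $n$. We may assume that $\ell$ is constant and that both functions vanish at $x_0$, which we take as base vertex. The straight paths defining the edges converge to a loop $\gamma\subset Z_Q'$ of length at most $\rho\ell$. Note that $\gamma''\subset U$.

For a point $z\in U$ and $j=1,2$, put
$$F_j(z)=\inf\bigl(\lim f_{j,n}(y_n)+|\alpha|\bigr).$$
The infimum is over sequences $(y_n)$ representing a point of $Z_Q$ and paths $\alpha$ in $U$ from that point to $z$. Extend $F_j$ linearly over horizontal edges. By Lemma 6.1, $F_j$ is finite and differs from $\lim f_{j,n}$ by at most 1 on $Z_Q$. It is 1-Lipschitz along paths in $U$.

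Replacing $\lim f_{j,n}$ by $F_j$ changes the sum by at most $3\ell$, using summation by parts for $j=2$. The new sum differs from $\int_\gamma F_1\,dF_2$ by at most $\rho^2\ell$. Proposition 5.1 now gives a contradiction. ∎

**Lemma 6.3.** *There is $\Delta$ such that, for each $R$ and almost all $n$, geodesic triangles with sides of length at most $R$ are $\Delta$-slim in every $Y_r$.*

*Proof.* Use Lemma 6.2 with $24R$ in place of $R$. Let $\gamma$ be a geodesic of length at most $R$. Let $\alpha$ be a 3-quasigeodesic edge path with the same endpoints. Let $z$ be a vertex of $\gamma$ at maximal distance $s$ from $\alpha$.

Take $a,b\in\gamma$ at distance $2s$ on either side of $z$, stopping at an endpoint if necessary. Join $a$ and $b$ to nearest points of $\alpha$, and connect these along $\alpha$. The resulting path has length at most $20s$ and avoids the open $s$-ball about $z$. Together with $[a,b]$ it forms a loop of length at most $24s$.

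For $f_1=\max\{0,s-d(z,\cdot)\}$ and $f_2=d(a,\cdot)$, the sum in Lemma 6.2 equals $s^2$. So $s^2\le\psi(24s)$, and hence $s\le s_0$ for some $s_0$ depending only on $\psi$.

Nearest points on $\alpha$ to consecutive vertices of $\gamma$ bound subpaths of length at most $3(2s_0+1)$, and these subpaths cover $\alpha$. Thus $\alpha$ lies within $7s_0+3$ of $\gamma$.

Now consider a triangle with vertices $x,y,w$, and let $w'\in[x,y]$ be nearest to $w$. Both $[x,w'][w',w]$ and $[y,w'][w',w]$ are 3-quasigeodesics. So $[x,y]$ lies within $7s_0+3$ of $[x,w]\cup[y,w]$. Allowing corners in the interiors of edges changes the constant by a bounded amount. ∎

Let $\widetilde Y_r$ be the cover of $Y_r$ corresponding to the normal subgroup generated by loops of length at most $R$. The covering map is isometric on balls of radius $R/10$. By Lemma 6.3, these balls satisfy the four-point condition with a constant depending only on $\Delta$.

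Cone a loop of length at most $R$ to one of its vertices by geodesics. Slimness then expresses it as a product of conjugates of loops whose lengths are bounded in terms of $\Delta$. So for large $R$, (T1) applies with $\sigma=R/10$, and we obtain:

**Corollary 6.4.** *There is $\Delta_1$ such that, for each sufficiently large $R$ and almost all $n$, every $\widetilde Y_r$ is $\Delta_1$-hyperbolic.*

Take $B_0=B^{(1)}$ and $R\ge\ell_0$. By (3), $\widetilde Y_r=Y$. So $Y$ is hyperbolic, and hence so is $G$. Together with Proposition 3.1, this proves Theorem A. ∎

## 7. Proof of Theorem B

The action flares by Proposition 3.1, so §§4–6 apply. Let $X_*=p^{-1}(B_0)$. Let $Y_*$ be the graph with the same vertices, in which two vertices are adjacent if they are joined in $X_*$ by a path of $d_n$-length at most 1. Then $Y_*\subset Y_c$. The group $H$ acts properly and cocompactly on $X_*$ and on $Y_*$.

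### Consecutive spaces are undistorted

**Lemma 7.1.** *There is $C_1$ such that, for each $R$ and almost all $n$, the following holds. Let $W\subset W^+$ be one of the inclusions $Y_r\subset Y_{r+1}$ with $r\ge c$, or $Y_*\subset Y_c$. If $x,y$ are vertices of $W$ with $d_{W^+}(x,y)\le R$, then $d_W(x,y)\le C_1d_{W^+}(x,y)$.*

*Proof.* Consider a sequence of such pairs $x_n,y_n$ with constant $W^+$-distance $\ell\geq1$, and use the $x_n$ as base vertices. It suffices to bound $\lim d_W(x_n,y_n)$ by a uniform multiple of $\ell$. Here "uniform" means independent of $R$ and of the sequence. The $W^+$-geodesics give a path $\alpha$ from $x$ to $y$ in $Z$, of length at most $\rho\ell$.

Let $Z_W$ be the set of points represented by vertices of $W$. We first establish two facts.

**(a)** *Suppose $a,b\in Z_W$ lie on one leaf, or are at uniformly bounded distance. Then the $W$-distance between their representatives is at most a uniform multiple of $d_Z(a,b)+1$.*

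**(b)** *Suppose a subarc of $\alpha$ of length at most 2 meets two distinct leaves of $I(x,y)$. Then each of these leaves contains a point of $Z_W$ uniformly close to the subarc.*

For $W=Y_r$, fact (a) follows from Lemmas 4.1 and 6.1. Fact (b) follows from (Q3), since $\alpha$ lies over $Q_{r+1+c}$ and every leaf of $I(x,y)$ meets $Z_Q$.

For $W=Y_*$, define *$B_0$-straight* paths in $X_*$ using the intrinsic metric of $B_0$ in place of $d_B$. Since $B_0$ is quasi-isometrically embedded, their number of pieces is linearly bounded in terms of $d_B$. By $H$-cocompactness, their length is bounded in terms of the $X$-distance between their endpoints. So the proofs of Lemma 2.2 and Lemma 4.1(1),(2) apply to them, with comparison paths anywhere in $X$. This proves (a). It also gives a path $\beta$ from $x$ to $y$ that is a limit of paths in $X_*$.

For (b), join points of the subarc on the two leaves by a straight path $\mu$. It has uniformly bounded length and lies over a uniform neighbourhood of $B_0$. Apply Lemma 4.3 to $\mu$, using a subpath of $\beta$ between the two leaves for both comparison paths. Let $[z_n,g_nz_n]\subset X_{v_n}$ be one of the resulting segments. The element $g_n$ fixes a vertex of $B_0$, so $g_n\in H$.

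Fix $n$ and drop it from the notation. Join $z$ to a vertex $z'\in X_*$ by a polygonal path $\pi$ with uniformly many pieces. Since $g$ fixes $v$, the vertices $g^{\pm j}z'\in X_*$ project uniformly close to $v$. So they are joined in $X_*$ by a polygonal path with uniformly many pieces. By Lemma 2.1, the vertical geodesic $[g^{-j}z,g^jz]$ lies in a uniform neighbourhood of
$$g^{-j}\pi\ \cup\ X_*\ \cup\ g^j\pi .$$
By Lemma 4.3(1) and the Morse lemma, this geodesic passes uniformly close to $z$. Letting $j\to\infty$, we see that $z$, and hence $gz$, is uniformly close to $X_*$ in $X$. Applying this to the first and last segments of $\mu$ proves (b).

We now use the ladder retraction $\Pi$ onto $I(x,y)$. Cut $\alpha$ at points $z_0=x,\dots,z_q=y$ into at most $\rho\ell+1$ arcs of length at most 2. Whenever $\Pi(z_i)\ne\Pi(z_{i+1})$, Lemma 4.2 and (b) give points of $Z_W$ on these two leaves that are uniformly close to $z_i$.

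List these points in order, preceded by $x$ and followed by $y$. Consecutive points lie on one leaf or are uniformly close. Both the number of points and the sum of the consecutive distances are at most a uniform multiple of $\ell$. Fact (a) finishes the proof. ∎

Fix $R$ large in terms of $\Delta$, $\Delta_1$, $C_1$ and $\ell_0$. Then fix $n$ for which Corollary 6.4 and Lemma 7.1 both hold.

Each inclusion $Y_r\subset Y_{r+1}$ lifts to a map $\widetilde Y_r\to\widetilde Y_{r+1}$. By Lemma 7.1, this map takes geodesics to paths that are $C_1$-quasigeodesics at scale $R/10$. By (T2), it is a quasi-isometric embedding with constants depending only on $C_1$ and $\Delta_1$. It is also injective: two vertices with the same image are within $R/10$ of each other and have the same projection to $Y_r$.

By (3), any loop in $Y_r$ lifts to a loop in $\widetilde Y_s$ for some $s\ge r$. By injectivity, it already lifts to a loop in $\widetilde Y_r$. Thus $\widetilde Y_r=Y_r$. So the graphs $Y_r$ are uniformly hyperbolic, and the inclusions $Y_r\subset Y_{r+1}$ are uniform quasi-isometric embeddings.

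By Lemma 7.1 and (T2), $Y_*\subset Y_c$ is also a quasi-isometric embedding. Hence $H$ is hyperbolic.

### The boundary map

Fix a vertex $o\in Y_*$. Put $W_0=Y_*$, and $W_j=Y_{c+\rho j}$ for $j\ge1$. These graphs are uniformly hyperbolic, and the inclusions $W_j\subset W_{j+1}$ are uniform quasi-isometric embeddings. Moreover, $W_j$ contains the $j$-ball of $Y$ about $o$. So
$$d_{W_j}(o,z)=d_Y(o,z)\quad\text{whenever either side is at most }j.\tag{4}$$

For a vertex $x\in Y_*$, choose a geodesic $\gamma_j$ from $o$ to $x$ in each $W_j$. Put $x_j=\gamma_j(j)$ for $0\le j\le d_Y(o,x)$. By (4), $d_Y(o,x_j)=j$, and the last of these points is $x$.

By the Morse lemma in $W_{j+1}$, the point $x_j$ is within a uniform distance $M$ of some $\gamma_{j+1}(i)$. By (4), $|i-j|\le M$. Hence $d_Y(x_j,x_{j+1})\le2M+1$. Also $d_Y(x_i,x_j)\ge|i-j|$ for all $i,j$. So $(x_j)$ is a uniform quasigeodesic from $o$ to $x$ in $Y$.

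Let $y$ be another vertex of $Y_*$, and let $P_j$ be the Gromov product $(x|y)_o$ in $W_j$. A quasi-isometric embedding of hyperbolic spaces changes Gromov products by at most an affine function. So there is a uniform $A>1$ with
$$1+P_j\ge A^{-j}(1+P_0).$$

Suppose $P_j\ge j$. Then $x_j$ and $y_j$ are defined, by (4), and they are uniformly close, by hyperbolicity of $W_j$. By the Morse lemma in $Y$, both $[o,x]$ and $[o,y]$ pass uniformly close to $x_j$. Therefore $(x|y)_o^Y\ge j-C$ for a uniform $C$.

The condition $P_j\ge j$ holds whenever $(2A)^j\le1+P_0$. Hence
$$(x|y)^Y_o\ \ge\ \frac{\log\bigl(1+(x|y)_o^{Y_*}\bigr)}{\log 2A}-C-1 .$$
The orbit maps $H\to Y_*$ and $G\to Y$ are quasi-isometries, so this gives the inequality in Theorem B. That inequality shows that sequences converging in $\partial H$ converge in $\partial G$, and that the resulting extension is well defined and continuous. ∎
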